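\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Lsr}{\mathscr{L}}
\newcommand{\Nsr}{\mathscr{N}}
\newcommand{\Rsr}{\mathscr{R}}
\newcommand{\p}{\partial}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Ch}{\mathbf{Ch}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\pr}{pr}

\title[Equisingularity and equimultiplicity]{topological equisingularity does not imply equimultiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
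Let $F_\tau$ be a topologically trivial family of reduced hypersurface germs. Zariski's multiplicity conjecture for families asserts that the multiplicity of $F_\tau$ is constant, and this is known when the singularities are isolated. We show that the conjecture is false in general. We construct a normal hypersurface in $\Cbb^{32}$ and an ambient isotopy of it which moves a triple point along a line of double points. The construction starts from the graph deformations of two Brieskorn polynomials, and alters them so that two singular strata acquire loops of coprime finite orders. As an application, we show that topological triviality implies neither Thom's condition $A_f$ nor the constancy of the corank.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Zar}, Zariski asked whether the multiplicity of a hypersurface can be recovered from its embedded topology. Let $F_\tau:(\Cbb^n,0)\to(\Cbb,0)$ be reduced germs depending holomorphically on $\tau\in(\Cbb,0)$, and let $V(F_\tau)$ be their zero sets. The family is \emph{topologically trivial}, or \emph{topologically equisingular}, if there are a neighbourhood $X$ of $0$ and open embeddings $\psi_\tau:X\to\Cbb^n$, depending continuously on small $\tau$, such that
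\[
\psi_\tau(0)=0,\qquad \psi_\tau^{-1}\big(V(F_\tau)\big)=V(F_0)\cap X .
\]
Zariski's multiplicity conjecture for families says that the multiplicity of $F_\tau$ at $0$ is then independent of $\tau$; see \cite[Conjecture 1.4]{Ey} and \cite{ER}.

For isolated singularities this is a theorem of Fern\'andez de Bobadilla and Pe\l ka \cite{BP}. Massey \cite{Ma} extended it to families with constant L\^e numbers and to aligned singularities. In the other direction, the recent preprints \cite{OA1,OA2} give pairs of ambiently homeomorphic isolated singularities with different multiplicities. By \cite{BP}, such a pair is never joined by a topologically trivial family. So the conjecture for families has remained open, in the non-isolated case.

The difference between the two cases is visible in the theory of Lagrangian specialisation. The Milnor numbers of a holomorphic function form a constructible function $\mu$. Liao \cite{Li} obtains its characteristic cycle $\Ch(\mu)$ from the limit of MacPherson's graph construction; see also \cite{PP}. For the total space of a topologically trivial family of isolated singularities, $\Ch(\mu)$ is a multiple of the conormal space of the parameter axis, by the theorem of L\^e and Saito \cite{LS}. In general one would like to know how much of this cycle, and of the numerical invariants attached to it, is controlled by topology. It is known that the L\^e numbers can vary \cite{Bo}. We prove that even the multiplicity can vary.

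\begin{theorem}\label{main}
There are a polynomial $f$ on $\Cbb^{32}$ and a vector $e\neq0$ with the following properties.
\begin{enumerate}[(i)]
\item The hypersurface $V(f)$ is reduced and normal. Its multiplicity is $3$ at the origin, and is $2$ at $\tau e$ for every $\tau\neq0$.
\item There are an open neighbourhood $X$ of the origin and homeomorphisms $H_\tau$ of the pair $(X,V(f)\cap X)$, depending continuously on small $\tau\in\Cbb$, with $H_0=\mathrm{id}$ and $H_\tau(0)=\tau e$.
\end{enumerate}
Consequently $F_\tau(p)=f(p+\tau e)$ is a topologically trivial family of irreducible hypersurface germs which is not equimultiple.
\end{theorem}

The polynomial is written down in \eqref{f}. It is explicit apart from one summand whose coefficients are to be chosen generically.

\begin{corol}\label{cor}
\begin{enumerate}[(i)]
\item The corank of the Hessian is not constant in the family $F_\tau$.
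\item The total space of this family satisfies neither Thom's condition $A_F$ nor Whitney's condition $A$ along the parameter axis. The function $\mu$ of $f$ is constant on the line $\Cbb e$ near $0$, but the support of $\Ch(\mu)$ contains a covector at $0$ which does not annihilate $e$.
\item If $m<m'\le 3m/2$, there is a topologically trivial family of reduced hypersurface germs whose general member has multiplicity $m$ and whose special member has multiplicity $m'$.
\end{enumerate}
\end{corol}

For isolated singularities, the corank is constant in topologically trivial families by \cite{Sa}, and Thom's condition holds by \cite{LS}.

Here is the idea. Let $h$ and $h'$ be suspensions of the plane curves $s_1^2+s_2^3$ and $s_1^5+s_2^7$, in separate variables, and consider
\[
tzz'+zh+z'h'.
\]
Its multiplicity along the $t$-axis jumps at $t=0$. Two components of its singular locus are given by $tz+h'=0$ and $tz'+h=0$. These are the total spaces of the graph deformations studied in \cite[\S\S 2.2--2.3]{Li}. Away from the $t$-axis, the function $t$ fails to be a stratified submersion only along the $(z,z')$-plane. Its vanishing cycles there are twisted by roots of unity of orders $6$ and $35$, and for this reason they have no integral cohomology. They are nevertheless detected in the infinite cyclic covers of two singular strata. We add terms of high order which preserve the local structure along the plane, but force the loops responsible for these covers to have orders dividing $6$ and $35$. After that, no local system on any stratum can detect the degeneration at $t=0$. Quinn's isotopy extension theorem \cite{Qu} converts this fact into homeomorphisms.

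Some of the ingredients have a history. That $1-\zeta$ is a unit when the order of $\zeta$ is not a prime power is the mechanism behind Brieskorn's singular topological manifolds \cite{Br,Mi}. Vanishing cycles which are locally non-zero but globally acyclic are used by Corr\^ea, Koll\'ar, Schreieder and Wang \cite{CKSW} to hide singular fibres of projective morphisms. Our additional terms are modelled on affine modifications \cite{KZ}. We use nothing from \cite{OA1,OA2}.

The uncorrected polynomial is examined first, in \S\ref{model}, where we prove the vanishing statement and locate the obstruction. The correction and the proof of Theorem \ref{main} occupy \S\ref{example}.

\section{vanishing cycles of a graph deformation}\label{model}

\subsection{}\label{notation}
Most objects in this paper come in two copies, one unprimed and one primed. Each statement has a mirror image, obtained by exchanging the copies, which has the same proof. We fix
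\[
(p_1,p_2)=(2,3),\quad N=6,\qquad\qquad (p_1',p_2')=(5,7),\quad N'=35 .
\]
We use the following notations throughout.
\begin{itemize}
\item $u=(a,v,s_1,s_2,b_0,\dots,b_3,\lambda_0,\dots,\lambda_3)\in\Cbb^{12}$, and
\[
h(u)=av+s_1^{p_1}+s_2^{p_2}+\sum_{i=0}^3b_i\lambda_i .
\]
The variables $u'$ and the polynomial $h'(u')$ are the primed copies. Both $h$ and $h'$ are weighted homogeneous with an isolated critical point.
\item $w\in\Cbb^3$ and $W(w)=w_1^3+w_2^3+w_3^3$.
\item $x=(z,z',u,u',w)\in\Cbb^{29}$, and $t$ is one further coordinate.
\item $\Pi=\{u=u'=w=0,\ t=0\}\subset\Cbb^{30}$ is the $(z,z')$-plane.
\item For $\theta\in\Rbb$, the map $m_\theta:\Cbb^{12}\to\Cbb^{12}$ multiplies $a$ and the $b_i$ by $e^{i\theta}$, multiplies $s_j$ by $e^{i\theta/p_j}$, and fixes $v$ and $\lambda$. Thus $h\circ m_\theta=e^{i\theta}h$.
\end{itemize}

The \emph{model} is the polynomial
\[
f_{\mathrm{mod}}=tzz'+zh(u)+z'h'(u')+W(w).
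\]
On the open set $z\ne0$ we may replace $t$ by the coordinate $k=tz+h'(u')$. Then
\begin{equation}\label{chart}
f_{\mathrm{mod}}=z'k+zh(u)+W(w),\qquad t=\frac{k-h'(u')}{z}.
\end{equation}
This open set has three strata: the complement of the hypersurface, its regular part, and its singular locus $\{z'=k=u=w=0\}$. In the coordinates $(z,z',k,u,u',w)$, each of them is a product with the $u'$-space. The flow
\[
\rho_\theta(z,z',k,u,u',w)=(e^{-i\theta}z,\ e^{i\theta}z',\ e^{-i\theta}k,\ m_\theta u,\ m'_{-\theta}u',\ w)
\]
preserves both functions in \eqref{chart}. On $\Pi$ it is a circle action of period $2\pi$. On the slice $u'=0$ it has period $2\pi N$. For a point $y$ of this slice, we call $\theta\mapsto\rho_\theta(y)$, $0\le\theta\le2\pi N$, a \emph{long orbit}.

\subsection{}
For a bounded complex $K$ of sheaves of abelian groups, we write
\[
\Phi_t(K)=\big(R\Gamma_{\{\mathrm{Re}\,t\ge0\}}K\big)\big\vert_{t=0}
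\]
for its vanishing cycles \cite[\S8.6]{KS}. This functor commutes with proper direct images. Local systems are allowed to have arbitrary abelian groups as stalks.

Let $O\subset\Pi$ be an orbit of $\rho$ on which $z\neq0$. In the coordinates of \eqref{chart}, let $\Nsr=\Nsr_0\times B$ be a neighbourhood of $O$, where $\Nsr_0$ is a $\rho$-invariant open subset of the slice $u'=0$ and $B$ is a polydisc about $0$ in the $u'$-space.

\begin{proposition}\label{vanishing}
Let $j:Y\to\Nsr$ be the inclusion of one of the three strata. Let $\Lsr$ be a local system on $Y$ whose monodromy along every long orbit in $Y$ is trivial. Then
\[
R\Gamma\big(O,\Phi_t(Rj_*\Lsr)\big)=0 .
\]
\end{proposition}

\begin{proof}
Since $Y=Y_0\times B$, the local system $\Lsr$ is pulled back from a local system $\Lsr_0$ on $Y_0$, and $K=Rj_*\Lsr$ is pulled back from a complex $K_0$ on $\Nsr_0$. Let $C_l$ ($l=1,2$) be the group of $p_l'$-th roots of unity, acting on the coordinate $s_l'$. The group $C=C_1\times C_2$ acts on $B$, hence on $K$, and it preserves $t$ and fixes $O$ pointwise. Let $\mathscr H$ be the restriction to $O$ of a cohomology sheaf of $\Phi_t(K)$. Then $C$ acts on each stalk $\mathscr H_y$.

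We claim that $\sum_{g\in C_l}g$ acts on $\mathscr H_y$ as zero. Let $\pi:\Nsr\to\overline{\Nsr}$ be the quotient by $C_l$, which replaces $s_l'$ by the coordinate $\sigma=(s_l')^{p_l'}$. We have $K=\pi^*\overline K$, where $\overline K$ is pulled back from $K_0$, and $t=\bar t\circ\pi$. The endomorphism $\sum g$ of $\pi_*\pi^*\overline K$ is the composition of the trace $\pi_*\pi^*\overline K\to\overline K$ with the adjunction $\overline K\to\pi_*\pi^*\overline K$. Now $\p\bar t/\p\sigma=-1/z\ne0$. So $\bar t$ can be taken as a local coordinate in place of $\sigma$, and $\overline K$ is constant in that direction. Hence $\Phi_{\bar t}(\overline K)=0$. As $\pi$ is finite and $\pi^{-1}\pi(y)=\{y\}$, we have $\Phi_t(K)_y=\Phi_{\bar t}(\pi_*K)_{\pi(y)}$, and the claim follows.

Therefore $\mathscr H_y$ is a module over
\[
\Zbb[C]\Big/\Big(\sum_{g\in C_1}g,\ \sum_{g\in C_2}g\Big)\cong\Zbb[\zeta_{p_1'}]\otimes\Zbb[\zeta_{p_2'}]\cong\Zbb[\zeta_{N'}].
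\]
A generator $g$ of $C$ maps to a primitive $N'$-th root of unity. Since $N'$ is not a prime power, $g-1$ acts invertibly on $\mathscr H_y$.

Parallel transport lifts the flow $\rho$ to $\Lsr$. This makes $\mathscr H$ an $\Rbb$-equivariant sheaf on $O$, so it is a local system. Its monodromy $\Theta$ is the action of $\rho_{2\pi}$. At time $2\pi N$ the flow is the identity on $\Nsr_0$, and by hypothesis its lift is the identity on $\Lsr_0$. On $B$ it multiplies $s_l'$ by $e^{-2\pi iN/p_l'}$ and fixes the other coordinates. This is a generator $g$ of $C$, because $N$ is prime to $N'$. Thus $\Theta^N$ is the action of a generator of $C$. It follows that $\Theta^N-1$, and hence $\Theta-1$, is invertible. So $H^*(O,\mathscr H)=0$ for every cohomology sheaf $\mathscr H$.
\end{proof}

\begin{remark}
The model is not yet a counterexample. Its singular stratum in $z\neq0$ is $\Cbb^*\times\Cbb^{12}$, with coordinates $(z,u')$. The intersection of this stratum with a level $t=\eta\ne0$ is $\{h'\neq0\}$. The inclusion is not a homotopy equivalence, since the infinite cyclic cover of $\{h'\ne0\}$ has the homotopy type of the Milnor fibre of $h'$. Proposition \ref{vanishing} shows what is missing: the long orbits in this stratum ought to be null-homotopic.
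\end{remark}

\subsection{}
To achieve this we shall extend the singular stratum across a locus where $z$ vanishes to order $N$. The transversal singularity $zh(u)$ must not degenerate there. The following polynomial is the device which prevents it from doing so. Let $c,\varphi_1,\varphi_2$ be indeterminates, and put
\begin{align*}
E_0&=-c^Nv+\sum_{j=1}^2\sum_{i=1}^{p_j}\binom{p_j}{i}a^{i-1}c^{N-iN/p_j}s_j^{p_j-i}\varphi_j^{\,i},\\
E&=z(av+s_1^{p_1}+s_2^{p_2})+E_0,\qquad\qquad q=\p E/\p v=za-c^N .
\end{align*}

\begin{lemma}\label{E}
\begin{enumerate}[(i)]
\item With $\sigma_j=c^{N/p_j}s_j+a\varphi_j$, we have
\[
aE=\sigma_1^{p_1}+\sigma_2^{p_2}+q\,(av+s_1^{p_1}+s_2^{p_2}).
\]
\item For $z\neq0$ we have $E=z(\tilde a\tilde v+\tilde s_1^{\,p_1}+\tilde s_2^{\,p_2})$. Here
\[
\tilde a=q/z,\qquad \tilde s_j=s_j+c^{N-N/p_j}\varphi_j/z,
\]
and $\tilde v-v$ is a polynomial in $z^{\pm1},a,s,c,\varphi$ which vanishes when $s=\varphi=0$.
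\item The polynomials $z\,\p_cE$ and $z\,\p_{\varphi_j}E$ belong to the ideal $(\p_aE,\p_vE,\p_{s_1}E,\p_{s_2}E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the binomial formula. The same formula shows that $E-qv-z\sum_j\tilde s_j^{\,p_j}$ vanishes when $a=c^N/z$. This expression does not involve $v$, and it vanishes when $s=\varphi=0$. We define $\tilde v-v$ to be its quotient by $q$, which gives (ii).

For (iii), let $\xi$ be one of the polynomial vector fields
\[
z\p_{\varphi_j}-c^{N-N/p_j}\p_{s_j},\qquad
z\p_c+Nc^{N-1}\p_a-\sum_j\Big(N-\frac N{p_j}\Big)c^{N-N/p_j-1}\varphi_j\,\p_{s_j}.
\]
It annihilates $z$, $q$, $\tilde s_1$ and $\tilde s_2$. By (ii), $\xi E=q\,\xi\tilde v$ vanishes on $\{q=0,\ z\neq0\}$. Since $q$ is irreducible, the polynomial $\xi E$ is divisible by $q=\p_vE$.
\end{proof}

\section{the counterexample}\label{example}

\subsection{}
Put $d=1260$ and $A=210$. From now on we substitute the following monomials in $E_0,E$ and in their primed copies $E_0',E'$:
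\begin{align*}
c&=(\lambda_0')^{244}\lambda_3', &\varphi_1&=(\lambda_0')^{1154}\lambda_1', &\varphi_2&=(\lambda_0')^{699}\lambda_2',\\
c'&=\lambda_0^{41}\lambda_3, &\varphi_1'&=\lambda_0^{335}\lambda_1, &\varphi_2'&=\lambda_0^{179}\lambda_2 .
\end{align*}
In both copies the degrees are
\[
\deg c=(d+A)/N,\qquad \deg\varphi_j=\big(2d-(p_j-1)A\big)/p_j .
\]
Let $\Rsr$ be the vector space of homogeneous polynomials $R(\lambda,\lambda')$ of degree $2d$ which vanish both on $\lambda=0$ and on $\lambda'=0$. For $R\in\Rsr$ we define
\begin{equation}\label{f}
\begin{split}
f={}&tzz'+zh(u)+z'h'(u')+W(w)\\
&+E_0+E_0'-(\lambda_0')^d\sum_{i=0}^3\lambda_ib_i'-\lambda_0^d\sum_{i=0}^3\lambda_i'b_i+R(\lambda,\lambda').
\end{split}
\end{equation}
We will show that Theorem \ref{main} holds for $R$ in a dense Zariski open subset of $\Rsr$, with $e$ the unit vector on the $t$-axis. The polynomial involves $30$ variables. The remaining two are added in \S\ref{quinn}, for a reason of dimension. Until then $V=V(f)\subset\Cbb^{30}$.

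Every monomial of $f$ has degree at least $3$, and the quadratic part of $f$ at the point $x=0$, $t=\tau$ is $\tau zz'$. The critical locus of $f$ lies in $\{w=0\}$, which has codimension $3$. So $V$ is reduced and normal, and part (i) of Theorem \ref{main} holds for every $R$.

Give $t$ the weight $0$, and give the other variables of both copies the positive weights
\[
\begin{array}{c|c|c|c|c|c|c}
z&a&v&s_j&b_i&\lambda_i&w_i\\ \hline
d&A&d-A&d/p_j&d-1&1&2d/3
\end{array}
\]
Then $f$ is weighted homogeneous of degree $2d$. We denote the corresponding action of $\Cbb^*$ by $(x,t)\mapsto(r\cdot x,t)$.

The term $c^Nv$ of $E_0$ has degree $d+A$ in $\lambda'$. The term indexed by $(j,i)$ has degree $d+id/p_j-(i-1)A$ in $\lambda'$. This is at least $d$, because $i\le p_j$ and $d=6A\geq(p_j-1)A$. Thus
\begin{equation}\label{order}
E_0\in(\lambda')^d,\qquad E_0'\in(\lambda)^d .
\end{equation}

\subsection{}
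We first show that the new terms create no degeneration away from $\Pi$. Write $\mathbf f$ for $f$ considered as a function on $\Cbb^{30}\times\Rsr$.

\begin{proposition}\label{field}
Near any point of $\Cbb^{30}\times\Rsr$ with $(u,u',w)\neq0$, there is a holomorphic vector field $\xi$ with $\xi\mathbf f=0$ and $\xi t=1$.
\end{proposition}

\begin{proof}
Let $I$ be the ideal generated by the partial derivatives of $\mathbf f$ with respect to $x$ and to the coefficients of $R$. We have to show that $\p_t\mathbf f=zz'$ lies in $I$ near the given point.

The ideal $I$ contains every monomial of degree $2d$ in $(\lambda,\lambda')$ which involves both groups of variables. It also contains
\[
\p_{b_i'}\mathbf f=z'\lambda_i'-(\lambda_0')^d\lambda_i .
\]
Multiplying this by monomials of degree $d-1$ in $(\lambda,\lambda')$, we obtain
\begin{equation}\label{b}
z'\mathfrak b\subset I,\qquad\text{where }\mathfrak b=(\lambda')\cdot(\lambda,\lambda')^{d-1}.
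\end{equation}
By \eqref{f} and \eqref{order}, for each of the twelve coordinates $y$ of $u$ we have
\[
\p_y\mathbf f\equiv z\,\p_yh+\p_yE_0'\pmod{\mathfrak b}.
\]
The polynomial $E_0'$ depends on $u$ only through $c',\varphi_1',\varphi_2'$. By the chain rule and the mirror image of Lemma \ref{E} (iii), $z'\p_yE_0'$ lies in the ideal generated by the derivatives of $E'$ with respect to $a',v',s_1',s_2'$. These four variables occur in $\mathbf f$ only through $E'$. Hence $z'\p_yE_0'\in I$. Together with \eqref{b} this gives
\[
zz'\,\p_yh\in I .
\]
By symmetry $zz'\,\p_{y'}h'\in I$ for every coordinate $y'$ of $u'$, and clearly $\p_{w_i}W\in I$. If $(u,u',w)\ne0$, one of the partial derivatives of $h$, $h'$, $W$ is a unit.
\end{proof}

Now take the canonical Whitney stratification of the hypersurface $\mathbf f=0$ \cite[Ch.~VI]{Te}, and add its complement as a stratum. This stratification is algebraic, and the regular part of the hypersurface is a stratum. It is determined by the local analytic structure. In particular it is $\Cbb^*$-invariant, and the vector fields of Proposition \ref{field} are tangent to the strata. So $t$ is a submersion on each stratum $\Sigma$ wherever $(u,u',w)\neq0$, and
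\[
\Sigma_0=\Sigma\cap\{t=0,\ (u,u',w)\neq0\}
\]
is smooth.

\emph{We fix $R$ to be a regular value of the projections of all the $\Sigma$ and all the $\Sigma_0$ to $\Rsr$.} Such $R$ fill a dense Zariski open set. The slice $\Cbb^{30}\times\{R\}$ is transverse to the strata, so it inherits an algebraic $\Cbb^*$-invariant Whitney stratification. At a point of $\Sigma_0$ in this slice, the map $(t,R)$ is a submersion on $\Sigma$. Therefore
\begin{equation}\label{subm}
\text{$t$ is a stratified submersion on $\Cbb^{30}$ at every point of $\{t=0\}\setminus\Pi$.}
\end{equation}

Choose an open disc $\Delta$ about $0$ such that $\Delta^*=\Delta\setminus\{0\}$ contains no critical value of $t$ on any stratum. From now on, a \emph{stratum} is a connected component of the intersection of one of the above strata with $(\Cbb^{29}\setminus\{0\})\times\Delta$. There are finitely many. Among them are the complement $U$ of $V$ and the regular part $V_\reg$ of $V$, both taken over $\Delta$. (The latter is connected because $V$ is normal and $V\cap(\Cbb^{29}\times\Delta)$ is connected.)

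\subsection{}\label{local}
Next we describe $f$ along $\Pi$. Let us call a point of $\Sing V$ \emph{ordinary} if, near it, the hypersurface $\mathbf f=0$ in $\Cbb^{30}\times\Rsr$ is analytically the product of an isolated hypersurface singularity with a manifold. Near an ordinary point, $\Sing V$ lies in a single stratum.

With $k=tz+h'(u')$ as before, we can write
\begin{equation}\label{split}
f=E+z'k+\sum_{i=0}^3\lambda_iG_i+W(w)
\end{equation}
for some polynomials $G_i$ in $x$ and the coefficients of $R$. By \eqref{order},
\[
G_i\equiv zb_i-(\lambda_0')^db_i'+R_i(\lambda')\pmod{(\lambda)},\qquad R_i(\lambda')=\frac{\p R}{\p\lambda_i}(0,\lambda').
\]
For $z\neq0$, put $\tilde b_i=G_i/z$ and $\tilde u=(\tilde a,\tilde v,\tilde s,\tilde b,\lambda)$, in the notation of Lemma \ref{E} (ii). Then
\begin{equation}\label{normalform}
f=z'k+zh(\tilde u)+W(w),\qquad t=\frac{k-h'(u')}{z}.
\end{equation}
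On $\{z\neq0,\lambda=0\}$ the substitution $(t,a,s,v,b)\mapsto(k,\tilde a,\tilde s,\tilde v,\tilde b)$ is triangular and invertible, and the other coordinates, including $\lambda$, are unchanged. Hence $(z,z',k,\tilde u,u',w)$ is a coordinate system near every compact subset of $\{z\ne0,\lambda=0\}$. The substitution depends holomorphically on $R$, and $k$ and $\tilde u$ vanish on $\Pi$. Comparing \eqref{normalform} with \eqref{chart}, we conclude:

\begin{proposition}\label{samemodel}
Near each orbit $O\subset\Pi$ on which $z\neq0$, the pair $(f,t)$ is isomorphic to $(f_{\mathrm{mod}},t)$ by an isomorphism which is the identity on $\Pi$. The strata correspond to the three strata of the model.
\end{proposition}

By \eqref{normalform}, the set
\[
S^\circ=\{z\neq0,\ z'=k=\tilde u=w=0\}\cong\Cbb^*\times\Cbb^{12}
\]
is an open subset of $\Sing V$ consisting of ordinary points. It has coordinates $(z,u')$, and $t=-h'(u')/z$ on it. Its part over $\Delta$ is connected, and we let $S$ be the stratum containing that part. Let $\gamma$ be the unit circle in the $z$-axis, which is a loop in $S$. Define $S'$ and $\gamma'$ symmetrically. The transversal Milnor numbers along $S$ and $S'$ are $16$ and $192$, so $S\neq S'$. The only strata whose closures meet $\Pi\setminus\{0\}$ are $U$, $V_\reg$, $S$ and $S'$.

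The next statement is the purpose of the additional terms in \eqref{f}.

\begin{proposition}\label{loop}
The loop $\gamma^N$ is null-homotopic in $S$.
\end{proposition}

\begin{proof}
For $|\zeta|\le1$, let $\delta(\zeta)$ be the point with
\[
z=\zeta^N,\quad a=a'=1,\quad \lambda'=(1,0,0,\zeta),\quad b_i'=R_i(\lambda'),\quad v'=-\sum_ib_i'\lambda_i',
\]
all the other coordinates, including $t$, being zero. At this point $c=\zeta$ and $\varphi_1=\varphi_2=0$. Also $q=k=G_i=0$. By Lemma \ref{E} (ii), $\delta(\zeta)\in S^\circ$ for $\zeta\neq0$.

Near $\delta(0)$ the function $a$ is a unit. Put $n=av+s_1^{p_1}+s_2^{p_2}$. By \eqref{split} and Lemma \ref{E} (i),
\[
\mathbf f=a^{-1}\big(\sigma_1^{p_1}+\sigma_2^{p_2}+qn\big)+z'k+\sum_i\lambda_iG_i+W(w).
\]
The functions $\sigma_1,\sigma_2,q,n,z',k,\lambda_i,G_i,w_i$ vanish at $\delta(0)$. At that point
\[
d\sigma_j=d\lambda_j',\qquad dq=dz,\qquad dn=dv .
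\]
Moreover $dG_i\equiv-db_i'$ modulo $d\lambda,d\lambda'$ and the differentials of the coefficients of $R$, and $dk\equiv dv'$ modulo $da',db',d\lambda'$. So these functions are part of a coordinate system. After the unit $a^{-1}$ is absorbed in $\sigma_1,\sigma_2,q$, the function $\mathbf f$ depends on these coordinates only and has an isolated critical point in them. Thus $\delta(0)$ is an ordinary point of $\Sing V$, and the whole disc $\delta$ lies in $S$.

The boundary of the disc lies in $S^\circ\cap\{t=0\}\cong\Cbb^*\times\{h'=0\}$, and $z$ has winding number $N$ along it. Since $\{h'=0\}$ is contractible, the boundary is homotopic to $\gamma^N$.
\end{proof}

\subsection{}
Let $L\subset\Cbb^{29}$ be the unit sphere. For a stratum $Y$, put $\Lambda=Y\cap(L\times\Delta)$. The weighted action of $\Rbb_{>0}$ preserves $t$ and identifies $Y$ with $\Rbb_{>0}\times\Lambda$. The sets $\Lambda$ form a Whitney stratification of $L\times\Delta$. By Thom's first isotopy lemma \cite{Mat}, $t:\Lambda\to\Delta$ is a locally trivial fibration over $\Delta^*$. Its fibres there are non-empty, since by \eqref{subm} and \S\ref{local} no stratum is contained in $\{t=0\}$. We use a subscript $\eta$ for the fibre over $\eta\in\Delta^*$.

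\begin{theorem}\label{homotopy}
For every stratum $Y$ and every $\eta\in\Delta^*$, the inclusion $\Lambda_\eta\to\Lambda$ is a homotopy equivalence.
\end{theorem}

\begin{proof}
The statement is unaffected by shrinking $\Delta$. If the closure of $\Lambda$ does not meet $\Pi$, then by \eqref{subm} and the isotopy lemma $\Lambda\to\Delta$ is a trivial fibration. So we may assume that $Y$ is one of $U,V_\reg,S,S'$.

\emph{Step 1. The space $V_{\reg,\eta}$ is simply connected, and $f$ induces $\pi_1(U_\eta)\cong\pi_1(\Cbb^*)$.}

We use \cite[Lemma 1.5]{No}: if a morphism $P\to Q$ of smooth connected varieties has connected general fibre $F$, and is smooth at some point of every fibre, then $\pi_1(F)\to\pi_1(P)\to\pi_1(Q)\to1$ is exact. Apply this to the maps
\[
(z,z',u,u'):V_{\reg,\eta}\to\Cbb^{26},\qquad (z,z',u,u',f):U_\eta\to\Cbb^{26}\times\Cbb^* .
\]
Every fibre contains points with $w\neq0$, and the maps are smooth there. The general fibre is the Milnor fibre of $W$, which is simply connected \cite{Mi}.

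\emph{Step 2. In the charts of Proposition \ref{samemodel}, every long orbit in $Y$ is null-homotopic in $Y$.}

For the singular stratum this is Proposition \ref{loop}. In $U$ or $V_\reg$, we may move the initial point slightly, within the stratum and the slice $u'=0$, so that $t=k/z\neq0$. Both $t$ and $f$ are constant on the orbit, so Step 1 applies. The same holds in the mirror charts, where $z'\ne0$.

\emph{Step 3. For every local system $\Lsr$ on $Y$ we have $H^*(\Lambda,\Lambda_\eta;\Lsr)=0$.}

Let $j$ be the inclusion of $Y$ in $(\Cbb^{29}\setminus\{0\})\times\Delta$, and let $K=Rj_*\Lsr$. This complex is pulled back from $L\times\Delta$, so forming its vanishing cycles commutes with restriction to $L\times\Delta$. The direct image of $K\vert_{L\times\Delta}$ under the proper map $t$ is locally constant on $\Delta^*$. Its stalk at $\eta$ is $R\Gamma(\Lambda_\eta,\Lsr)$ and its stalk at $0$ is $R\Gamma(\Lambda,\Lsr)$. Hence
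\[
H^*(\Lambda,\Lambda_\eta;\Lsr)\cong H^*\big(L,\Phi_t(K)\big).
\]
By \eqref{subm} and local triviality, $\Phi_t(K)\vert_L$ is supported on the $3$-sphere $L\cap\Pi$. This sphere is fibred over $S^2$ by the orbits of $(z,z')\mapsto(e^{-i\theta}z,e^{i\theta}z')$. On each orbit $z\neq0$ or $z'\neq0$. By Proposition \ref{samemodel}, Step 2 and Proposition \ref{vanishing}, or by their mirror images, $\Phi_t(K)$ has no cohomology on any orbit. By proper base change its direct image on $S^2$ is zero.

\emph{Step 4. The map $\pi_1(\Lambda_\eta)\to\pi_1(\Lambda)$ is an isomorphism.}

Step 3 with constant coefficients shows that $\Lambda_\eta$ is connected. Let $\pi=\pi_1(\Lambda)$ and let $\pi_\eta$ be the image of $\pi_1(\Lambda_\eta)$. Step 3 in degree $0$, for the $\pi$-module of all functions $\pi/\pi_\eta\to\Zbb$, shows that every $\pi_\eta$-invariant function is constant. So $\pi_\eta=\pi$.

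For $V_\reg$, injectivity is trivial by Step 1. For $U$ it follows from Step 1, since $f:U_\eta\to\Cbb^*$ extends to $U$. It remains to treat $Y=S$, the case of $S'$ being symmetric. The closure $\overline\Lambda$ meets $\Pi$ only in $\gamma$. Viewing $\Lambda$ as $S/\Rbb_{>0}$, we identify a neighbourhood of $\gamma$ in $\overline\Lambda$ with a neighbourhood of $u'=0$ in $\{|z|=1\}\times\Cbb^{12}$, where $t=-h'(u')/z$. Choose a Milnor radius $\epsilon$ for $h'$, shrink $\Delta$ accordingly, and put
\[
D=\{|z|=1,\ |u'|\le\epsilon,\ t\in\Delta\}.
\]
Stratify $\overline\Lambda\setminus\operatorname{int}D$ with $D\cap\{|u'|=\epsilon\}$ as an additional stratum. Then $t$ is a proper stratified submersion on it, hence a trivial fibration. So the inclusion $\Lambda_\eta\cup D\to\Lambda$ is a homotopy equivalence. Now $z$ makes $D$ a bundle over the circle with contractible fibre. It makes $D_\eta$ a bundle whose fibre is the Milnor fibre of $h'$, which is simply connected \cite{Mi}. Thus $\pi_1(D_\eta)\cong\pi_1(D)$, and van Kampen's theorem gives $\pi_1(\Lambda_\eta)\cong\pi_1(\Lambda)$.

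Finally, a map of connected manifolds which induces isomorphisms on $\pi_1$ and on cohomology with all local coefficients is a homotopy equivalence, by Whitehead's theorem applied to the universal covers.
\end{proof}

\subsection{}\label{quinn}
To pass from homotopy equivalences to homeomorphisms, we recall Quinn's theory; see also \cite[\S1.5 and \S3]{HW}. Let $X$ be a locally compact separable metric space, partitioned into finitely many locally closed strata which are manifolds without boundary and satisfy the frontier condition.

\begin{definition}\cite{Qu}
The space $X$ is homotopically stratified if the following hold for all pairs of distinct strata $Z\subset\overline Y$.
\begin{enumerate}[(a)]
\item Some neighbourhood of $Z$ in $Z\cup Y$ can be deformed into $Z$, within $Z\cup Y$, by a homotopy which fixes $Z$ and keeps the points of $Y$ in $Y$ until the last instant.
\item Let $\mathrm{holink}(Z\cup Y,Z)$ be the space of paths $\omega:[0,1]\to Z\cup Y$ with $\omega^{-1}(Z)=\{0\}$. Then $\omega\mapsto\omega(0)$ is a fibration of this space over $Z$.
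\end{enumerate}
\end{definition}

Whitney stratified spaces have these properties, because their strata have mapping cylinder neighbourhoods \cite{Mat,Qu}. The result we need is the following.

\begin{theorem}\label{isotopy}\cite[Theorem 1.1]{Qu}
Let $X$ be homotopically stratified, and suppose that all strata have real dimension at least $5$. Then every stratum preserving isotopy of a closed union of strata, starting at the identity, extends to a stratum preserving isotopy of $X$ starting at the identity.
\end{theorem}

Condition (b) will be checked with the help of an approximate parallel transport.

\begin{lemma}\label{transport}
Let $\Lambda$ be a smooth manifold, and let $t:\Lambda\to\Cbb$ be a smooth map which is a submersion and a locally trivial fibration over $\Cbb^*$. Suppose that the inclusions of the fibres over $\Cbb^*$ in $\Lambda$ are homotopy equivalences. Then there is a continuous map $\Gamma:\Lambda\times\Cbb\times(0,1]\to\Lambda$ such that
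\[
\Gamma(\ell,t(\ell),\epsilon)=\ell,\qquad |t(\Gamma(\ell,\tau,\epsilon))-\tau|\le2\epsilon .
\]
\end{lemma}

\begin{proof}
Let $\mathbb D=\{|\tau|\le1\}$ and $\mathbb E=\{|\tau|\ge1\}$. Let $G\subset\Lambda\times\Cbb$ be the graph of $t$. It is a closed submanifold transverse to $\Lambda\times S^1$, so the pairs used below can be triangulated.

Consider the space of paths $\omega$ in $\Lambda$ with $t(\omega(1))\in\mathbb E$. The map $\omega\mapsto(\omega(0),t(\omega(1)))$ is a fibration of this space over $\Lambda\times\mathbb E$. Its fibres are the homotopy fibres of the inclusions $t^{-1}(\tau)\to\Lambda$, so they are weakly contractible. The constant paths form a section over $G\cap(\Lambda\times\mathbb E)$, which therefore extends to $\Lambda\times\mathbb E$. Taking end points, we get $\Gamma_1:\Lambda\times\mathbb E\to\Lambda$ with $t(\Gamma_1(\ell,\tau))=\tau$. It is homotopic, relative to the graph, to the projection $\pr$ onto $\Lambda$.

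On $(\Lambda\times S^1)\cup(G\cap(\Lambda\times\mathbb D))$, take the map which is $\Gamma_1$ on the first piece and $\pr$ on the second. It is homotopic to $\pr$, so it extends to $\Lambda\times\mathbb D$. We compose the extension with a retraction of $\Lambda$ onto $t^{-1}(\mathbb D)$. In this way $\Gamma_1$ is defined on $\Lambda\times\Cbb$. It satisfies $\Gamma_1(\ell,t(\ell))=\ell$, and it maps $\Lambda\times\mathbb D$ into $t^{-1}(\mathbb D)$.

Choose radial homeomorphisms $\kappa_\epsilon$ of $\Cbb$, continuous in $\epsilon$, which are the identity on $|\tau|\le\epsilon/2$ and map $\mathbb D$ onto $\epsilon\mathbb D$. A trivialisation $t^{-1}(\Cbb^*)\cong t^{-1}(S^1)\times\Rbb_{>0}$ lifts them to homeomorphisms $\tilde\kappa_\epsilon$ of $\Lambda$, equal to the identity near $t^{-1}(0)$. Put
\[
\Gamma(\ell,\tau,\epsilon)=\tilde\kappa_\epsilon\,\Gamma_1\big(\tilde\kappa_\epsilon^{-1}\ell,\ \kappa_\epsilon^{-1}\tau\big).
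\]
This point lies over $\tau$ if $|\tau|\geq\epsilon$, and over $\epsilon\mathbb D$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Only (ii) remains to be proved. Regard $f$ as a polynomial on $\Cbb^{30}\times\Cbb^2$, independent of the last two coordinates $y$. Let
\[
X=\Cbb^{29}\times\Delta\times\Cbb^2,\qquad Z=\{0\}\times\Delta\times\Cbb^2 .
\]
We partition $X$ into the closed stratum $Z$ and the sets $Y\times\Cbb^2$, where $Y$ runs over the strata of $(\Cbb^{29}\setminus\{0\})\times\Delta$. Each $Y$ is $\Rbb_{>0}$-invariant and its image under $t$ contains $\Delta^*$. So $Z$ lies in the closure of each $Y\times\Cbb^2$, and the frontier condition holds. All strata have real dimension at least $6$, and $V(f)\cap X$ is a union of strata.

We claim that $X$ is homotopically stratified. Outside $Z$ the stratification is Whitney, so only the pairs $(Z,Y\times\Cbb^2)$ have to be considered. Condition (a) is given by $(x,t,y)\mapsto(r\cdot x,t,y)$, with $r$ decreasing from $1$ to $0$.

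For (b), identify $\Delta$ with $\Cbb$ by a radial diffeomorphism. By Theorem \ref{homotopy}, Lemma \ref{transport} applies to $\Lambda$. Write the points of $Y\times\Cbb^2$ as $(r,\ell,y)\in\Rbb_{>0}\times\Lambda\times\Cbb^2$. Since $L$ is compact, such points converge to $(\tau,y_0)\in Z$ if and only if
\begin{equation}\label{conv}
r\to0,\qquad t(\ell)\to\tau,\qquad y\to y_0 .
\end{equation}
Let $\omega$ be a path in the homotopy link, with $\omega(\epsilon)=(r(\epsilon),\ell(\epsilon),y(\epsilon))$ for $\epsilon>0$. Let $(\tau_\nu,y_\nu)$, $0\le\nu\le1$, be a path in $Z$ starting at $\omega(0)$. Define $\omega_\nu(0)=(\tau_\nu,y_\nu)$, and for $\epsilon>0$
\[
\omega_\nu(\epsilon)=\Big(r(\epsilon),\ \Gamma\big(\ell(\epsilon),\,t(\ell(\epsilon))+\tau_\nu-\tau_0,\,\epsilon\big),\ y(\epsilon)+y_\nu-y_0\Big).
\]
Then $\omega_0=\omega$. By \eqref{conv} and the estimate in Lemma \ref{transport}, this formula is jointly continuous in $\nu$, in $\epsilon\in[0,1]$, and in any parameters on which the two given paths depend continuously. This is the homotopy lifting property, and the claim is proved.

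Return to the original coordinate $t$ on $\Delta$. Choose two compactly supported smooth vector fields on $Z$ which are equal to $\p/\p\,\mathrm{Re}\,t$ and $\p/\p\,\mathrm{Im}\,t$ near the origin. Apply Theorem \ref{isotopy} to their flows, for positive and for negative times. We obtain continuous families $H^1_\theta,H^2_\theta$ $(-1\le\theta\le1)$ of stratum preserving homeomorphisms of $X$ which extend these flows and are the identity for $\theta=0$. Put
\[
H_\tau=H^1_{\mathrm{Re}\,\tau}\circ H^2_{\mathrm{Im}\,\tau}.
\]
Then $H_\tau$ preserves $V(f)\cap X$, and $H_\tau(0)=\tau e$ for small $\tau$. The embeddings $\psi_\tau(p)=H_\tau(p)-\tau e$ trivialise the family $F_\tau$. Its members are irreducible germs because $V(f)$ is normal.
\end{proof}

\subsection{}
We close with the consequences stated in the introduction.

\begin{proof}[Proof of Corollary \ref{cor}]
The quadratic part of $F_\tau$ is $\tau zz'$. So the corank is $32$ for $\tau=0$ and $30$ otherwise, which is (i).

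At the points of $\Pi$ with $zz'\neq0$ we have $f=0$ and $df=zz'\,dt$. These points accumulate at the origin. At the same points, with $\tau=0$, the differential of $F(p,\tau)=F_\tau(p)$ is $zz'(dt+d\tau)$. Its kernel is a fixed hyperplane which does not contain the parameter axis. Hence both regularity conditions fail. The projectivised characteristic cycle of $\mu$ is the exceptional divisor of the blow-up of the Jacobian ideal, embedded in the projectivised cotangent bundle (\cite{PP}, \cite[Proposition 2.1]{Li}). By the same computation, its fibre over the origin contains $[dt]$. On the other hand, the homology of the Milnor fibre of a reduced germ depends only on the embedded topological type \cite{Le}. So $\mu$ is constant on $\Cbb e$ near $0$. This proves (ii).

For (iii), let $r=m'-m$. Take the product of $r$ copies of $F_\tau$, in separate sets of variables, with $m-2r$ further coordinate functions. This is a reduced germ, of multiplicity $m'$ for $\tau=0$ and $m$ otherwise. The family is trivialised by the product of $r$ copies of $\psi_\tau$ with the identity.
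\end{proof}

Our homeomorphisms preserve the hypersurface, as the conjecture requires. We do not claim that they preserve the function $f$, and we have not tried to minimise the number of variables.

\begin{question}
Can the multiplicity jump in a family of functions which is topologically right trivial? What is the smallest dimension of the singular locus in a topologically trivial family of reduced hypersurfaces which is not equimultiple?
\end{question}

\end{document}
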